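# Solving Integer Programs in Fixed Dimension at the Cost of a Linear Program and a GCD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Integer programming in fixed dimension combines two classical problems. A linear program with $m$ constraints can be solved with $O(m)$ arithmetic operations, and the greatest common divisor of two $s$-bit integers can be found with $O(s)$. It has been open whether $O(m+s)$ operations suffice for integer programming itself. This was known for two variables. For three or more, the best bound was Eisenbrand's randomized $O(m+s\log m)$ from 2003.

We give a deterministic algorithm with $O(m+s)$ arithmetic operations in every fixed dimension. Its bit complexity is $O((m+\log s)M(s))$, where $M(s)$ is the cost of one multiplication, which matches the best known bounds for the two classical problems. We also show that the problem is in NC if and only if Euclid's algorithm is. Finally, with a fixed number of integer variables and arbitrarily many continuous ones, a constant number of linear programs suffices, regardless of the encoding length.

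The algorithm recursively covers an optimal solution by a constant number of slices. The main step finds a slicing direction with a constant number of lattice reductions, performed at objective values that are determined by volume alone.

**Keywords:** integer programming, fixed dimension, flatness, lattice reduction

## 1 Introduction

Lenstra's theorem [19], that integer programs with a fixed number of variables are solvable in polynomial time, is a basic tool in optimization and algorithmic number theory. The precise cost of the task has nevertheless remained unclear. Consider the program

$$\max\{c^\top x : Ax\le b,\ x\in\mathbb Z^n\},\tag{1}$$

where $n$ is fixed, $A$ has $m$ rows, and all coefficients are integers with at most $s$ bits. Two simpler problems set a benchmark. Without the integrality constraints, $O(m)$ arithmetic operations suffice [20]. Computing $\gcd(a_1,a_2)$, which is the minimum of $a_1x_1+a_2x_2$ over the integer points with $a_1x_1+a_2x_2\ge1$, takes $O(s)$ operations with Euclid's algorithm. The natural target for (1) is therefore $O(m+s)$.

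Eisenbrand and Laue [12] reached this target for $n=2$. For $n\ge3$, the best bound known to us is due to Eisenbrand [10]. He solved the case of constantly many constraints with $O(s)$ operations, and obtained an expected $O(m+s\log m)$ operations in general through Clarkson's sampling method [7]. This left open whether the planar bound holds in every fixed dimension; see [1, 11] for surveys. In the bit model the gap is larger. There, these operation counts give bounds that are at least quadratic in $s$, although lattice reduction in fixed dimension takes quasi-linear time [14, 22].

We close both gaps. Our recursion resembles a technique that Cevallos, Weltge and Zenklusen [4] developed for a different purpose. They slice a convex set recursively along flat directions, so that its mixed-integer hull is approximated by a number of slices that depends only on the accuracy and the number of integer variables. This lets them transfer lower bounds from linear to mixed-integer formulations. We adopt their setting and transfer algorithms. For a single objective our decomposition is exact, and we show that it can be found with a number of subroutine calls that is also independent of the data.

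We use the following conventions. An *arithmetic operation* is an addition, subtraction, multiplication, comparison or division with remainder of integers. Fractions are stored as pairs and are not reduced, so no gcd computations are hidden. We assume $s\ge\log_2(m+2)$, which holds up to a constant factor whenever no constraint is repeated. In the bit model, an operation or memory access on $O(s)$-bit integers costs $O(M(s))$. As usual, $M(s)/s$ is nondecreasing and $M(2s)=O(M(s))$; one may take $M(s)=s\log s$ [16].

### 1.1 Main results and consequences

We begin with the consequences for pure integer programs. To *solve* a program means to return an optimal solution, or to report that it is infeasible or unbounded.

**Theorem 1.** *For every fixed $n$, program (1) can be solved deterministically*

* *with $O(m+s)$ arithmetic operations on integers of $O(s)$ bits, and*
* *with $O((m+\log s)M(s))$ bit operations.*

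Every constraint has to be read, and a better dependence on $s$ in the second bound would improve on Schönhage's bound $O(M(s)\log s)$ for the gcd [23]. Table 1 compares Theorem 1 with earlier work.

| Algorithm | Dimension | Arithmetic operations | Bit operations |
|---|---|---|---|
| Lenstra [19], with bisection | any fixed | $O((m+s)s)$ | – |
| Eisenbrand–Rote [13] | 2 | $O(m+s\log m)$ | $O((m+\log m\log s)M(s))$ |
| Eisenbrand [10] | any fixed | $O(m+s\log m)$, expected | – |
| Eisenbrand–Laue [12] | 2 | $O(m+s)$ | – |
| Theorem 1 | any fixed | $O(m+s)$ | $O((m+\log s)M(s))$ |

*Table 1: Bounds for program (1). A dash stands for the arithmetic bound multiplied by $M(s)$.*

Planar integer programming has the same parallel complexity as Euclid's algorithm, by results of Deng [8] and of Shallcross, Pan and Lin-Kriz [25]. This also extends to higher dimensions.

**Theorem 2.** *For every fixed $n\ge2$, solving (1) is in NC if and only if computing the remainder sequence of Euclid's algorithm is in NC.*

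Both theorems come from a reduction that works for mixed-integer programs of any dimension. As in [4], we impose integrality on linear forms and consider

$$\max\{c^\top x : x\in D,\ Sx\in\mathbb Z^k\},\qquad D=\{x\in\mathbb R^\ell: Ax\le b\}.\tag{2}$$

Here $D$ is bounded and $A,b,c,S$ are integral. We call $L\ge\max\{\ell,2\}$ a *size bound* for (2) if all coefficients have at most $L$ bits, and every vertex of $D$ can be written as $p/q$ with $p\in\mathbb Z^\ell$ and $q\in\mathbb Z_{>0}$ having entries of at most $L$ bits. For $s$-bit coefficients, Cramer's rule gives a size bound $L=O(\ell(s+\log\ell))$.

**Theorem 3.** *Fix $k\ge1$. Given a size bound $L$, program (2) can be solved deterministically by solving $O(1)$ linear programs and performing $O(L)$ further arithmetic operations. Each linear program has $O(\ell+\log L)$ variables. It consists of at most $2k$ copies of $Ax\le b$ and $O(\log L)$ further constraints with $O(L)$-bit coefficients.*

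In this statement, the linear programming solver reports infeasibility or returns an optimal vertex, written with its least common denominator. For comparison, bisection on the objective value solves $\Theta(L)$ mixed-integer feasibility problems.

### 1.2 Organization of the paper

Section 2 introduces the quantity that serves as our measure of volume. Section 3 explains the approach and states the central reduction, which is proved in Section 4. Section 5 supplies its subroutines, and Section 6 derives Theorems 1–3. Section 7 discusses what remains open. The elementary proofs for Section 2 are in Appendix A.

## 2 Caps and chords: basic properties

From now on $k$ is fixed, and hidden constants depend only on $k$, or on $\ell$ where we say that $\ell$ is fixed. Norms are Euclidean.

Suppose that a polytope with $O(L)$-bit vertices is intersected with a hyperplane or halfspace with $O(L)$-bit coefficients. Every new vertex lies on an old edge, and so again has $O(L)$ bits. We only perform a constant number of such intersections in succession, starting from $D$ or $D\times D$. Hence the resulting vertices have $O(L)$ bits.

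Assume $D\neq\emptyset$ and let $\gamma=\max_{x\in D}c^\top x$. The *cap of depth* $\tau\ge0$, and the *width* of a row vector $a$ on this cap, are

$$D_\tau=\{x\in D: c^\top x\ge\gamma-\tau\},\qquad w_\tau(a)=\max\{a(x-y): x,y\in D_\tau\}.$$

Let $Y\in\mathbb Z^{r\times\ell}$ have rows $Y_1,\dots,Y_r$, where $1\le r\le k$. We define its *chord lengths* and their product by

$$d_i(\tau)=\max\{Y_i(x-y): x,y\in D_\tau,\ Y_j(x-y)=0\text{ for all }j<i\},\qquad \Phi_Y(\tau)=\prod_{i=1}^r d_i(\tau).$$

One should think of $\Phi_Y(\tau)$ as the volume of $Y(D_\tau)$. Each of its factors is the value of a linear program. We call a linear program *basic* if it consists of one or two copies of $Ax\le b$ and $O(1)$ further constraints, with all data of $O(L)$ bits.

**Lemma 4.** *The function $\Phi_Y$ is nondecreasing and satisfies $\Phi_Y(2\tau)\le2^r\Phi_Y(\tau)$. If $Y$ and $\tau$ have $O(L)$ bits, then $r$ basic linear programs and $O(\ell+\log L)$ arithmetic operations yield a rational $r\times r$ matrix $T$ with $O(L)$-bit entries such that, for all $u\in\mathbb R^r$:*

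1. *$0<\det T\le\max\{1,\Phi_Y(\tau)\}$ and $w_\tau(u^\top Y)\le2^r\|Tu\|$;*
2. *if $\Phi_Y(\tau)>0$, then $\det T=\Phi_Y(\tau)$ and $w_\tau(u^\top Y)\ge2^{-r}\|Tu\|$.*

By breaking ties in the objective, we can ensure that very shallow caps are small.

**Lemma 5.** *With $O(\ell+\log L)$ arithmetic operations one can compute an integral objective $c'$ with $O(L)$-bit entries and a positive integer $N=O(L)$ with the following properties. Every solution of (2) that is optimal for $c'$ is optimal for $c$. Moreover, the caps with respect to $c'$ satisfy*

$$D_{2^N}=D\qquad\text{and}\qquad\Phi_S(2^{-N})<1.\tag{3}$$

## 3 Outline of our techniques

Like Lenstra's algorithm and the decomposition in [4], our approach rests on Khinchine's theorem.

**Theorem 6 (Flatness Theorem, see [2, Sec. VII.8]).** *For every $k$ there is a number $\operatorname{Flt}(k)$ with the following property. If a convex body $K\subseteq\mathbb R^k$ contains no integer point, then some $v\in\mathbb Z^k\setminus\{0\}$ satisfies $\max_{z,z'\in K}v^\top(z-z')\le\operatorname{Flt}(k)$.*

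Suppose we know a depth $\tau$ such that $w_\tau(v^\top S)>\operatorname{Flt}(k)$ for all nonzero integer vectors $v$, while $w_\tau(v^\top S)=O(1)$ for one known $v$. By the first property, $D_\tau$ contains a feasible point, and hence all optimal ones. By the second, these lie on $O(1)$ parallel hyperplanes. On each hyperplane one integrality constraint disappears, and we can recurse.

Searching for such a cap is also the strategy of [10, 12, 13]. The difficulty is that testing one depth costs a lattice reduction. In [10], the work is shared among many depths by restricting to simplices whose caps change shape in a simple way. That restriction is the reason why sampling is needed when there are many constraints.

We instead choose the depth at which $S(D_\tau)$ has a prescribed constant volume. This is a convex optimization problem, with no lattice in it. At that depth, one reduction gives two pieces of information: a direction of constant width, and a sublattice of rank $k-1$ outside of which all directions are wide. We repeat the procedure within the sublattice. After $k$ rounds, the deepest of the $k$ caps has both required properties.

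To make this precise, fix an integer $W>64^k\operatorname{Flt}(k)$, and let $N$ be as in Lemma 5.

**Definition 7.** A power of two $\tau\in[2^{-N},2^N]$ is a *critical depth* for $Y\in\mathbb Z^{r\times\ell}$ if

* (a) $\tau=2^N$ or $\Phi_Y(\tau)\ge W^r$, and
* (b) $\tau=2^{-N}$ or $\Phi_Y(\tau)\le(2^{r+1}W)^r$.

**Definition 8.** Let $T$ be a nonsingular rational $r\times r$ matrix. A *reduction* of $T$ is a unimodular matrix $U$ with columns $u_1,\dots,u_r$ such that

$$\|Tu_1\|\le32^r|\det T|^{1/r}\quad\text{and}\quad\operatorname{dist}\big(Tu_r,\operatorname{span}(Tu_1,\dots,Tu_{r-1})\big)\ge32^{-r}|\det T|^{1/r}.$$

All of our results are derived from the following statement.

**Theorem 9.** *Program (2) can be solved by $O(\ell+\log L)$ arithmetic operations on $O(L)$-bit integers and $O(1)$ calls of the following kinds:*

* *solve a basic linear program;*
* *find a critical depth for a matrix with $O(L)$-bit entries, for the intersection of $D$ with at most $k$ hyperplanes and an objective, all with $O(L)$-bit coefficients;*
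* *given a matrix of order at most $k$ with $O(L)$-bit entries, find a reduction with $O(L)$-bit entries.*

## 4 Covering an optimal solution by few slices

We first derive Theorem 9 from a statement about a single slicing step.

**Proposition 10.** *Let $k\ge1$ and $D\ne\emptyset$. With the resources of Theorem 9, one can compute a unimodular matrix $V\in\mathbb Z^{k\times k}$ with first row $v^\top$, and a set $I$ of $O(1)$ integers, all with $O(L)$ bits, such that the following holds. If (2) is feasible, then some optimal solution $x$ satisfies $v^\top Sx\in I$.*

*Proof of Theorem 9.* We use a standard elimination step, as in [4]. One linear program settles the cases $D=\emptyset$ and $k=0$. Otherwise apply Proposition 10, and let $S'$ consist of the last $k-1$ rows of $VS$. For $\beta\in I$, put

$$D^\beta=\{x\in D:v^\top Sx=\beta\}.$$

As $V$ is unimodular, a point $x\in D^\beta$ satisfies $Sx\in\mathbb Z^k$ if and only if $S'x\in\mathbb Z^{k-1}$. We solve the programs given by $(D^\beta,c,S')$ recursively and return the best solution found, if there is one. The recursion tree has depth at most $k$ and constant degree, and all of its programs have size bound $O(L)$. ∎

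The next lemma describes what one reduction reveals about a cap.

**Lemma 11.** *Let $T$ be the matrix of Lemma 4 for $Y$ and $\tau$, and let $U$ be a reduction of $T$. Then:*

1. *$w_\tau(u_1^\top Y)\le64^r\max\{1,\Phi_Y(\tau)\}^{1/r}$;*
2. *every $u\in\mathbb Z^r$ outside the lattice generated by $u_1,\dots,u_{r-1}$ satisfies $w_\tau(u^\top Y)\ge64^{-r}\Phi_Y(\tau)^{1/r}$.*

*Proof.* Part 1 combines Lemma 4(1) with the first inequality of Definition 8. For part 2 we may assume $\Phi_Y(\tau)>0$. When $u$ is written in the basis $u_1,\dots,u_r$, its last coefficient is a nonzero integer. Hence $\|Tu\|$ is at least the distance in Definition 8, and Lemma 4(2) gives the claim. ∎

*Proof of Proposition 10.* By Lemma 5 we may assume (3). We compute $\gamma$ and start with the identity matrix $V^{(k)}$ of order $k$. For $r=k,k-1,\dots,1$, we do the following.

1. Let $Y^{(r)}$ consist of the first $r$ rows of $V^{(r)}S$.
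2. Find a critical depth $\tau_r$ for $Y^{(r)}$.
3. Compute the matrix $T$ of Lemma 4 for $Y^{(r)}$ and $\tau_r$, and a reduction $U$ of $T$.
4. Obtain $V^{(r-1)}$ from $V^{(r)}$ by multiplying the block of its first $r$ rows by $U^\top$ from the left.

Each $V^{(r)}$ is unimodular. Since there are only $k$ rounds, all entries have $O(L)$ bits.

Choose an index $\rho$ for which $\tau:=\tau_\rho$ is largest. We return $V=V^{(\rho-1)}$, with first row $v^\top$, and the set $I$ of integers between the minimum and the maximum of $v^\top Sx$ over $D_\tau$. Two basic linear programs determine $I$.

*Claim: $|I|=O(1)$.*

We have $Y^{(k)}=S$. Thus (3) and condition (a) exclude $\tau_k=2^{-N}$, and so $\tau\ge\tau_k>2^{-N}$. Condition (b) now gives $\Phi_{Y^{(\rho)}}(\tau)\le(2^{\rho+1}W)^\rho$. In round $\rho$ we have $v^\top S=u_1^\top Y^{(\rho)}$, so Lemma 11(1) yields

$$w_\tau(v^\top S)\le64^k\,2^{k+1}W.\qquad\diamond$$

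*Claim: $D_\tau$ contains every optimal solution.*

If $\tau=2^N$, then $D_\tau=D$. Otherwise $\tau_r<2^N$ for all $r$, and condition (a) gives $\Phi_{Y^{(r)}}(\tau_r)\ge W^r$ for all $r$.

Let $\Lambda_r$ be the lattice of row vectors generated by the first $r$ rows of $V^{(r)}$. By step 4,

$$\mathbb Z^k=\Lambda_k\supseteq\Lambda_{k-1}\supseteq\dots\supseteq\Lambda_0=\{0\}.$$

Any nonzero integer row vector $a$ lies in $\Lambda_r\setminus\Lambda_{r-1}$ for some $r$. Let $u\in\mathbb Z^r$ be its coordinate vector with respect to the first $r$ rows of $V^{(r)}$. Then $aS=u^\top Y^{(r)}$. Since $a\notin\Lambda_{r-1}$, the vector $u$ lies outside the lattice generated by the columns $u_1,\dots,u_{r-1}$ of round $r$. Lemma 11(2) gives

$$w_\tau(aS)\ge w_{\tau_r}(aS)\ge64^{-r}W>\operatorname{Flt}(k).$$

The polytope $S(D_\tau)$ is full-dimensional, because $\Phi_S(\tau)>0$. By Theorem 6 it contains an integer point. Hence (2) has a feasible point of value at least $\gamma-\tau$, and the claim follows. $\diamond$

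For every feasible $x$, the number $v^\top Sx$ is an integer. The two claims therefore prove the proposition. ∎

## 5 Computing reductions and critical depths

The subroutines in this section adapt known techniques. We give proofs because we need their precise costs.

### 5.1 Reductions via Euclid's algorithm

We use the framework of the LLL algorithm [18], with each swap replaced by a continued fraction computation as in [9]. The convergence argument is of the kind used in [15, 21].

**Lemma 12.** *Let $T$ be a nonsingular rational matrix of order $r\le k$ with $O(L)$-bit entries. A reduction of $T$ with $O(L)$-bit entries can be computed in $O(\log L)$ steps. Each step consists of $O(1)$ arithmetic operations on $O(L)$-bit integers, one rounding to a power of two, and at most one continued fraction computation. The total cost is $O(L)$ arithmetic operations, or $O(M(L)\log L)$ bit operations.*

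*Proof.* The case $r=1$ is trivial, so let $r\ge2$. After scaling, $T$ is integral. We maintain a basis $f_1,\dots,f_r$ of $T\mathbb Z^r$, starting with the columns of $T$. Write

$$f_i=f_i^*+\sum_{j<i}\mu_{ij}f_j^*$$

for its Gram–Schmidt decomposition. Put $B_j=\|f_j^*\|^2$ and $\Delta_j=B_1\cdots B_j$, with $\Delta_0=1$. Each $\Delta_j$ is a Gram determinant of integer vectors, and hence a positive integer. Before every step and at the end, we subtract integer multiples of earlier vectors from later ones to obtain $0\le\mu_{ij}<1$. This changes no $\Delta_j$.

*The step at position $j$, where $1\le j<r$.* If $B_j<256B_{j+1}$, we do nothing. Otherwise let $Q\ge4$ be the power of two with

$$Q^4\le B_j/B_{j+1}<16Q^4.$$

Put $\mu=\mu_{j+1,j}$ and $\tilde\mu=\lfloor\mu Q^2\rfloor/Q^2$. Let $p/q$ be the last convergent of $\tilde\mu$ with $q\le Q$, and let $p'/q'$ be its predecessor, which is $1/0$ for the first convergent. Then $pq'-p'q=\pm1$ and $|q\tilde\mu-p|\le1/Q$, so $|q\mu-p|\le2/Q$. We replace $(f_j,f_{j+1})$ by

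$$(qf_{j+1}-pf_j,\ q'f_{j+1}-p'f_j).$$

Among the numbers $\Delta_i$, only $\Delta_j$ changes. The new value of $B_j$ is

$$B_j'=(q\mu-p)^2B_j+q^2B_{j+1}\le\frac{5B_j}{Q^2}\le20\sqrt{B_jB_{j+1}}.\tag{4}$$

The bound $B_j'\le20\sqrt{B_jB_{j+1}}$ also holds when we do nothing.

*Sizes.* As $5/Q^2\le Q^{-1/2}$, a nontrivial step divides $\Delta_j$ by at least $\sqrt Q$. Initially $\Delta_j\le2^{O(L)}$, and always $\Delta_j\ge1$. Summing over the nontrivial steps, we obtain

$$\sum\log_2Q=O(L).\tag{5}$$

Moreover, $B_j\le\Delta_j\le2^{O(L)}$ throughout. Before each step and at the end, $\|f_i\|^2\le\sum_jB_j$, so the basis has $O(L)$ bits. The Gram–Schmidt data are recomputed from it with $O(1)$ operations.

*Number of steps.* Let $\xi_j=\log_2\Delta_j-\frac jr\log_2\Delta_r$, so that $\xi_0=\xi_r=0$. No step increases any $\xi_j$. By (4), the step at position $j$ achieves

$$\xi_j\le\tfrac12(\xi_{j-1}+\xi_{j+1})+5.$$

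Suppose that $\xi_i\le\theta\,i(r-i)$ for all $i$, where $\theta\ge10$. After the step at $j$,

$$\xi_j\le\theta\big(j(r-j)-1\big)+5\le\theta\big(j(r-j)-\tfrac12\big)\le\Big(1-\frac2{r^2}\Big)\theta\,j(r-j).$$

A sweep over $j=1,\dots,r-1$ thus replaces $\theta$ by $\max\{10,(1-2/r^2)\theta\}$. Initially $\theta=O(L)$ is valid, so $O(\log L)$ sweeps reach $\theta=10$. Then $\xi_1,\xi_{r-1}\le10r$. Since $\Delta_r=(\det T)^2$, this gives

$$\|f_1\|\le32^r|\det T|^{1/r}\qquad\text{and}\qquad\|f_r^*\|\ge32^{-r}|\det T|^{1/r}.$$

Hence $U=T^{-1}(f_1,\dots,f_r)$ is a reduction, and it has $O(L)$ bits.

*Cost.* Put $t=\log_2Q$. In the arithmetic model, repeated doubling finds $Q$ and Euclid's algorithm finds the two convergents with $O(t)$ operations. By (5), the total is $O(L)$.

In the bit model, $Q$ is read off from the bit length of $\lfloor B_j/B_{j+1}\rfloor$. Schönhage's algorithm [23] finds all partial quotients of the $O(t)$-bit fraction $\tilde\mu$ with $O(M(t)\log t)$ bit operations. Pairs of consecutive convergents are prefix products of $2\times2$ matrices of total bit length $O(t)$. Building a balanced product tree and descending it finds the required pair within the same bound. By (5), these costs sum to $O(M(L)\log L)$, and so do the remaining operations of the $O(\log L)$ steps. ∎

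### 5.2 Critical depths via convex programming

Call a closed set $\Omega\subseteq\mathbb R^r_{\ge0}$ *admissible* for $Y$ if

* every $d\in\Omega$ satisfies $d_1\cdots d_r\ge W^r$, and
* $(d_1(\tau),\dots,d_r(\tau))\in\Omega$ whenever $\Phi_Y(\tau)\ge(2^rW)^r$.

Consider the following program in the variables $\tau\in\mathbb R$ and $x^1,y^1,\dots,x^r,y^r\in\mathbb R^\ell$:

$$\begin{aligned}\min\ \tau\quad\text{s.t.}\quad&2^{-N}\le\tau\le2^N,\\&x^i,y^i\in D_\tau&&(1\le i\le r),\\&Y_j(x^i-y^i)=0&&(1\le j<i\le r),\\&\big(Y_1(x^1-y^1),\dots,Y_r(x^r-y^r)\big)\in\Omega.\end{aligned}\tag{6}$$

All constraints but the last are linear. Let $\tau^*$ be the optimal value, with $\tau^*=2^N$ if (6) is infeasible.

**Lemma 13.** *If $\Omega$ is admissible, then the smallest power of two $\tau\ge\tau^*$ is a critical depth for $Y$.*

*Proof.* If $\tau<2^N$, then (6) is feasible, and $\Phi_Y(\tau)\ge\Phi_Y(\tau^*)\ge W^r$. If $\tau>2^{-N}$, then $2^{-N}\le\tau/2<\tau^*$, so (6) has no solution of value $\tau/2$. Admissibility gives $\Phi_Y(\tau/2)<(2^rW)^r$, and Lemma 4 gives $\Phi_Y(\tau)\le(2^{r+1}W)^r$. ∎

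Binary search on the exponent finds $\tau$ with $O(\log L)$ comparisons between $\tau^*$ and powers of two. Once the numbers $2^{2^i}$ have been computed by squaring, each of these powers costs $O(1)$ operations.

## 6 Applications

### 6.1 Integer programs in fixed dimension

When $\ell$ is fixed, (6) can be handled in linear time. We use Clarkson's method [7], derandomized by Chazelle and Matoušek [6], with the simple grouping argument of Chan [5].

We also use Tarski's theorem [26]: every first-order formula over the ordered field of reals is equivalent to a Boolean combination of polynomial inequalities, with integer coefficients, in its free variables. Thus a formula of bounded length can be evaluated at $O(s)$-bit integers with $O(1)$ arithmetic operations on $O(s)$-bit integers.

**Lemma 14.** *Fix $e$. Let $\Gamma\subseteq\mathbb R^e$ be a compact convex set, given by a first-order formula of bounded length with $O(s)$-bit integer parameters. Let $H$ be a set of $m$ weak linear inequalities with $O(s)$-bit coefficients. For $G\subseteq H$, let $z(G)$ be the lexicographically smallest point of $\Gamma$ satisfying $G$, or $\infty$ if there is none. Then $O(m)$ arithmetic operations on $O(s)$-bit integers suffice to find $F\subseteq H$ with $|F|=O(1)$ and $z(F)=z(H)$.*

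*Proof.* The points of $\Gamma$ that are lexicographically smaller than $z(H)$ form a convex set, and none of them satisfies $H$. By Helly's theorem, there is $F^*\subseteq H$ with $|F^*|\le e+1$ and $z(F^*)=z(H)$.

Put $\varepsilon=1/(4(e+2)^2)$. Among any $g$ inequalities, only $O(g^e)$ subsets occur as the set violated by a point. A random sample of $O(\varepsilon^{-1}e\log g)$ inequalities meets all such subsets of size at least $\varepsilon g$ with positive probability. Fix a constant $g$ for which this sample size is at most $\varepsilon g$.

If $m\le4(e+2)g$, return $H$. Otherwise split $H$ into groups of size $g$, with fewer than $g$ inequalities left over. In each group find a sample as above by exhaustive search, using $O(1)$ operations. Let $G$ consist of these samples and the leftover inequalities. Then $|G|\le\varepsilon m+g$, and every point satisfying $G$ violates at most $\varepsilon m$ inequalities of $H$.

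Now repeat the following. Recursively find $F\subseteq G$ with $z(F)=z(G)$. If $z(F)=\infty$ or $z(F)$ satisfies $H$, return $F$. Otherwise add to $G$ all inequalities violated by $z(F)$. Each test involves only $O(1)$ inequalities, so it costs $O(1)$ operations by Tarski's theorem.

Whenever $G$ grows, $z(F)$ is lexicographically smaller than $z(H)=z(F^*)$, so a new member of $F^*$ enters $G$. There are therefore at most $e+2$ recursive calls. Each has at most $(e+2)\varepsilon m+g\le m/(2(e+2))$ inequalities. Their sizes sum to at most $m/2$, and the total cost is $O(m)$. ∎

*Proof of Theorem 1.* If (1) is feasible, it has a feasible point with $O(s)$ bits. If its optimum is finite, it has an optimal solution with $O(s)$ bits [24, Sec. 17.1]. We add the corresponding box constraints. A feasible program (1) is unbounded exactly if

$$\max\{c^\top y:Ay\le0,\ y\in[-1,1]^n\}>0,$$

which one linear program decides. It thus suffices to solve (2) with $\ell=k=n$, with $S$ the identity, and with $L=O(s)$. We implement the three kinds of calls in Theorem 9.

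*Linear programs.* These have $O(1)$ variables and $O(m)$ constraints. We introduce the negated objective as a first coordinate and apply Lemma 14, with $\Gamma$ a sufficiently large box. If the program is feasible, then $z(F)$ is an optimal vertex. Enumeration and Cramer's rule compute it with $O(1)$ further operations.

*Critical depths.* The set $\Omega=\{d\ge0:d_1\cdots d_r\ge W^r\}$ is admissible, and it is convex because the geometric mean is concave. Apply Lemma 14 to (6), with $\tau$ as the first coordinate. Here $H$ consists of the linear constraints, and $\Gamma$ is given by the last constraint and a box. Given $F$, each comparison of $\tau^*$ with a power of two is a formula of bounded length. Lemma 13 then yields a critical depth with $O(m+\log s)$ operations.

*Reductions.* These are computed by Lemma 12.

Apart from $O(1)$ reductions, the algorithm performs $O(m+\log s)$ arithmetic operations on $O(s)$-bit integers. The reductions cost $O(s)$ such operations, or $O(M(s)\log s)$ bit operations. Both bounds follow. ∎

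### 6.2 Parallel complexity

*Proof of Theorem 2.* Computing the remainder sequence is NC-reducible to planar integer programming [8, 25], which is a special case of (1).

Conversely, suppose that the remainder sequence is computable in NC. Then so are the partial quotients and, by prefix products, all convergents. We follow the proof of Theorem 1 without using Lemma 14.

A bounded linear program in fixed dimension is solved in NC by checking all bases in parallel. To find a critical depth, evaluate $\Phi_Y$ at all $2N+1$ powers of two in $[2^{-N},2^N]$ in parallel. Take the smallest one with $\Phi_Y\ge W^r$, or $2^N$ if there is none. By Lemma 4, this depth is critical.

By Theorem 9 and Lemma 12, the whole algorithm is now a sequence of $O(\log s)$ computations in NC, each on data of polynomial length. ∎

### 6.3 Arbitrarily many continuous variables

For Theorem 3 we turn (6) into a linear program. For this we need an admissible polyhedron with a small extended formulation. The construction is a hyperbolic version of the folding argument of Ben-Tal and Nemirovski [3]; see also [17].

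**Lemma 15.** *Let $J\ge2$ be a power of two. There is a system of $O(\log J)$ linear constraints with $O(J)$-bit coefficients, in nonnegative variables $a,a',g$ and $O(\log J)$ auxiliary variables, such that:*

1. *every solution satisfies $g^2\le aa'$;*
2. *for all $a,a'\in[2^{-J},2^J]$ there is a solution with $g=\sqrt{aa'/2}$.*

*Proof.* Put $h=\log_2(4J)$ and $q_j=2^{4J/2^j}$, so that $q_{j-1}=q_j^2$ and $q_h=2$. Set $a_0=2^Ja$ and $a_0'=2^{-J}a'$. For $j=1,\dots,h$, impose

$$a_j+q_ja_j'=a_{j-1}+q_ja_{j-1}',\qquad 0\le a_j\le a_{j-1},\qquad a_j\le q_ja_{j-1}'.$$

Finally, impose $g\le a_h$ and $g\le a_h'$.

In every solution all variables are nonnegative, and

$$q_j(a_{j-1}a_{j-1}'-a_ja_j')=(a_{j-1}-a_j)(q_ja_{j-1}'-a_j)\ge0.$$

Hence $g^2\le a_ha_h'\le aa'$, which is part 1.

For part 2, choose $a_j=\min\{a_{j-1},q_ja_{j-1}'\}$, so that the product $a_ja_j'$ stays constant. This step replaces the ratio $\lambda=a_{j-1}/a_{j-1}'$ by $\min\{\lambda,q_j^2/\lambda\}$. As $a_0/a_0'\in[1,q_0]$, induction gives $a_j/a_j'\in[1,q_j]$. Thus $a_h\ge a_h'\ge\sqrt{aa'/2}$. ∎

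*Proof of Theorem 3.* By Theorem 9 and Lemma 12, it remains to find a critical depth with one linear program of the stated form.

Take a complete binary tree of height $p=\lceil\log_2r\rceil$. Label $r$ leaves by nonnegative variables $d_1,\dots,d_r$, and the other leaves by the constant $W$. Give each inner node a variable, linked to the labels of its two children by the system of Lemma 15. Require the label of the root to be at least $W$. Let $\Omega$ be the projection of this polyhedron onto $(d_1,\dots,d_r)$.

By Lemma 15(1), the root label is at most the geometric mean of the leaf labels. So every $d\in\Omega$ satisfies $d_1\cdots d_r\ge W^r$.

Conversely, let $d_i=d_i(\tau)$, where $\Phi_Y(\tau)\ge(2^rW)^r$. Each $d_i$ is at most $2^{O(L)}$ and their product is at least $1$, so each is at least $2^{-O(L)}$. Label every inner node by $\sqrt{aa'/2}$, where $a,a'$ are the labels of its children. For a suitable $J=O(L)$, independent of $\tau$, all labels lie in $[2^{-J},2^J]$, and Lemma 15(2) applies. The root receives the label

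$$2^{-p/2}\big(\Phi_Y(\tau)W^{2^p-r}\big)^{1/2^p}\ge2^{-p/2+r^2/2^p}\,W\ge W,$$

where we used $p2^{p-1}\le r^2$. Hence $\Omega$ is admissible.

With this $\Omega$, program (6) is a bounded linear program in $O(\ell+\log L)$ variables. It has $2r$ copies of $Ax\le b$ and $O(\log L)$ further constraints. By Lemma 13, its value gives a critical depth after $O(\log L)$ more operations. ∎

## 7 Towards tight bounds

**Dependence on the encoding length.** Theorem 1 matches Euclid's and Schönhage's bounds for the gcd, but we prove no lower bound in terms of $s$. Our algorithm spends only $O(m+\log s)$ operations outside a constant number of reductions. Any further progress on reductions in the arithmetic model therefore carries over to integer programming.

**Dependence on the dimension.** We have not optimized the hidden constants, and exhaustive search and quantifier elimination make them very large. We do not know how small a function $f(n)$ can be in a deterministic bound of the form $f(n)(m+s)$.

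**Size of the linear programs.** The linear programs in Theorem 3 have $O(\log L)$ auxiliary variables and constraints. Binary search on the exponent of the depth avoids them, but uses $O(\log L)$ basic linear programs. It is open whether a constant number of basic linear programs suffices.

## A Caps and chords: proofs

*Proof of Lemma 4.* Put $K_\tau=Y(D_\tau-D_\tau)$. This set is convex and symmetric about the origin, and

$$d_i(\tau)=\max\{z_i:z\in K_\tau,\ z_1=\dots=z_{i-1}=0\}.$$

The sets $K_\tau$ grow with $\tau$. For $x^*\in D_0$ we have $\frac12(x^*+D_{2\tau})\subseteq D_\tau$, so $K_{2\tau}\subseteq2K_\tau$. This proves the first sentence of the lemma.

Now fix $\tau$. Let $z^i\in K_\tau$ attain $d_i=d_i(\tau)$, and take it from an optimal vertex of the defining linear program. Let $R=2^{O(L)}$ be an integer that bounds all $d_i$. The $i$-th row of $T$ is $z^i$ if $d_i>0$, and is $R^{-r}$ times the $i$-th unit vector otherwise.

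The matrix $T$ is upper triangular with positive diagonal. Its determinant is $\Phi_Y(\tau)$ if this number is positive, and is at most $1$ otherwise.

Note that $w_\tau(u^\top Y)=\max_{z\in K_\tau}u^\top z$. If $\Phi_Y(\tau)>0$, then all rows of $T$ and their negatives lie in $K_\tau$. Hence $w_\tau(u^\top Y)\ge\|Tu\|_\infty\ge2^{-r}\|Tu\|$.

For the upper bound, let $z\in K_\tau$. We construct numbers $\lambda_i$ with $|\lambda_i|\le2^{i-1}$, and with $\lambda_i=0$ if $d_i=0$, such that

$$z-\sum_{j\le i}\lambda_jz^j$$

lies in $2^iK_\tau$ and vanishes in its first $i$ coordinates. This holds for $i=0$. If it holds for $i-1$, then the $i$-th coordinate of the current vector has absolute value at most $2^{i-1}d_i$. A suitable $\lambda_i$ cancels it, and the result lies in $2^{i-1}K_\tau+2^{i-1}K_\tau=2^iK_\tau$.

For $i=r$ we get $z=\sum_i\lambda_iz^i$. Therefore $u^\top z\le2^r\|Tu\|$. ∎

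*Proof of Lemma 5.* Call a nonempty set $\{x\in D:Sx=z\}$ with $z\in\mathbb Z^k$ a *fiber*. The vertices of $D$ and of all fibers have $O(L)$ bits. So there is $\delta=2^{-O(L)}$ such that the values of $c$ at any two of these vertices are equal or differ by at least $\delta$.

Choose an integer $R=2^{O(L)}$ with $|S_i(x-y)|\le R$ for all rows $S_i$ of $S$ and all $x,y\in D$. Choose an integer $P=2^{O(L)}$ with $P\delta\ge2R$, and put

$$c'=Pc+S_1^\top.$$

Let $x$ be a solution of (2) that is optimal for $c'$. As $S_1$ is constant on fibers, $x$ maximizes $c$ on its fiber. If another fiber had a larger maximum for $c$, then its maximum for $c'$ would exceed $c'^\top x$ by at least $P\delta-R>0$. Hence $x$ is optimal for $c$.

Let $x^*$ be a vertex of $D$ that maximizes $c'$. By the same comparison, it maximizes $c$ over $D$. We claim that

$$|S_1(x^*-x)|\le c'^\top(x^*-x)\qquad\text{for all }x\in D.$$

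The left side is convex in $x$ and the right side is affine, so it suffices to consider vertices $x$. If $c^\top x=c^\top x^*$, then the right side equals $S_1(x^*-x)$ and is nonnegative. Otherwise it is at least $P\delta-R\ge R$. This proves the claim.

For the caps with respect to $c'$ and the matrix $Y=S$, we obtain $d_1(\tau)\le2\tau$. Hence $\Phi_S(\tau)\le2\tau R^{k-1}$. The values of $c'$ on $D$ span an interval of length at most $2^{O(L)}$, so a sufficiently large $N=O(L)$ satisfies both conditions in (3). The required powers of two are computed by repeated squaring. ∎
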